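\documentclass[a4paper,reqno,oneside,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}

\title{The asymptotics of the maximum length of $K_r$-Bootstrap Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In each step of the $K_r$-bootstrap process, every pair of vertices that would complete a copy of $K_r$ becomes an edge. Bollob\'as asked for the largest number $M_r(n)$ of steps that this process can take on $n$ vertices. We answer his question asymptotically for every $r\geq 5$ by showing that $M_r(n)=\left(\frac{r-3}{r-2}+o(1)\right)\binom n2$. In particular $M_5(n)=(1/3+o(1))n^2$, which disproves the last open case of a conjecture of Bollob\'as, Przykucki, Riordan and Sahasrabudhe. Our construction matches a recent upper bound of Liu, Nie, Piga and Sch\"ulke. We also sharpen that bound: $M_r(n)$ falls short of the Tur\'an number of $K_{r-1}$ by an amount between $n^{1+\eps}$ and $n^{2-\eps}$, for some $\eps=\eps(r)>0$.
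\end{abstract}

\section{Introduction}

Graph bootstrap percolation goes back to the work of Bollob\'as~\cite{Bol} on weak saturation. It owes its name to Balogh, Bollob\'as and Morris~\cite{BBM}, who studied it on random graphs. Given a \textit{starting graph} $G_0\subseteq K_n$, the \textit{$K_r$-process} is the sequence $G_0\subseteq G_1\subseteq\dots$ defined by
$$G_t=G_{t-1}\cup\{e\in E(K_n) \mid \text{$e$ lies in a copy of $K_r$ in $G_{t-1}\cup\{e\}$}\}.$$
Its \textit{running time} is the least $t$ with $G_{t+1}=G_t$, and $G_0$ \textit{percolates} if the process ends with $K_n$. Bollob\'as asked for the maximum running time $M_r(n)$ over all starting graphs on $n$ vertices. The survey of Fabian, Morris and Szab\'o~\cite{Survey} gives an account of this problem and its relatives.

For triangles one has $M_3(n)=\lceil\log_2(n-1)\rceil$. Bollob\'as, Przykucki, Riordan and Sahasrabudhe~\cite{BPRS} and, independently, Matzke~\cite{Matzke} proved that $M_4(n)=n-3$ and that $M_r(n)$ is superlinear for $r\geq5$. The former authors expected the process always to stop in subquadratic time.

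\begin{conjecture}[\cite{BPRS}]\label{conj}
If $r\geq5$, then $M_r(n)=o(n^2)$.
\end{conjecture}

Balogh, Kronenberg, Pokrovskiy and Szab\'o refuted this for $r\geq 6$. For $r=5$ they obtained an almost quadratic bound from Behrend's sets without three-term arithmetic progressions~\cite{Behrend}.

\begin{theorem}[\cite{BKPS}]
If $r\geq6$ and $n$ is large, then $M_r(n)\geq n^2/2500$. Moreover, $M_5(n)\geq n^{2-O(1/\sqrt{\log n})}$.
\end{theorem}

The case $r=5$ of Conjecture~\ref{conj} has remained open, and is singled out in~\cite{Survey} as probably the most pertinent question on running times. There was some evidence in its favour. Fabian, Morris and Szab\'o~\cite{FMS3} showed that for wheels with an odd rim of length at least $7$, the maximum running time is both $n^{2-o(1)}$ and $o(n^2)$. For cliques, the first improvement on the trivial bound $M_r(n)\leq\binom n2$ was found recently by Liu, Nie, Piga and Sch\"ulke.

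\begin{theorem}[\cite{LNPS}]\label{thm:LNPS}
For every $r\geq3$ we have $M_r(n)\leq\left(\frac{r-3}{r-2}+o(1)\right)\binom n2$.
\end{theorem}

Our main result is that this bound is attained for every $r\geq5$.

\begin{theorem}\label{thm:lower}
For every $r\geq5$ there is an $\eps>0$ such that, for all large enough $n$,
$$M_r(n)\geq\frac{r-3}{r-2}\cdot\frac{n^2}2-n^{2-\eps}.$$
Moreover, a running time this long is achieved by a starting graph that percolates.
\end{theorem}

\begin{corollary}
For every $r\geq5$ we have $M_r(n)=\left(\frac{r-3}{r-2}+o(1)\right)\binom n2$. In particular, $M_5(n)=\left(\frac13+o(1)\right)n^2$, and Conjecture~\ref{conj} fails for every $r\geq5$.
\end{corollary}

Thus restricting to percolating graphs does not change the asymptotics; up to a constant factor, this is shown for a broad family of infection rules in~\cite{Survey}. The main term in Theorem~\ref{thm:lower} is, up to $O(1)$, the Tur\'an number of $K_{r-1}$. Our second result strengthens Theorem~\ref{thm:LNPS}. It shows that the process always stops a superlinear number of steps short of this value.

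\begin{theorem}\label{thm:upper}
Let $r\geq5$ and $\eps=(2r-4)^{-r}$. For all large enough $n$,
$$M_r(n)\leq\frac{r-3}{r-2}\cdot\frac{n^2}2-n^{1+\eps}.$$
\end{theorem}

We do not determine the exponent of the second-order term, and leave this as an open problem.

The process behind Theorem~\ref{thm:lower} adds, one at a time, almost all edges of a complete $(r-2)$-partite graph. Each of these edges is added by a copy of $K_r$ that has one vertex in every part and two vertices in an auxiliary set of size $o(n)$. Unlike in the $K_5$-construction of~\cite{BKPS}, the edges at the auxiliary vertices are reused by polynomially many of these copies. This is why the $(6,3)$-theorem of Ruzsa and Szemer\'edi~\cite{RS} is no obstacle.

To exclude unwanted cliques we build on the geometric construction of Fox and Loh~\cite{FL}, in the form used by Alon, Moitra and Sudakov~\cite{AMS} to decompose nearly complete graphs into large induced matchings. (Gowers and Janzer~\cite{GJ} use related geometry for cliques.) That construction would need slightly more auxiliary vertices than ordinary ones. We therefore take a product of two such structures and share the necessary information between two auxiliary vertices, which saves almost a square root. The use of chains of cliques comes from~\cite{BPRS,Matzke}, and the idea of linking many chains into one comes from~\cite{BKPS} and was developed in~\cite{FMS3}.

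Section~\ref{sec:prelim} collects the definitions and tools. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower} and Theorem~\ref{thm:upper} in Section~\ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $r\geq5$ is fixed and
$$k=r-2\geq3,\qquad \rho=1-\frac1k=\frac{r-3}{r-2}.$$
Implicit constants depend only on $r$. A \textit{$t$-clique} is a set of $t$ pairwise adjacent vertices, and $K_r^-$ is $K_r$ with one edge removed. We identify a hypergraph with its set of edges. Its \textit{$2$-skeleton} is the graph in which two vertices are adjacent if some edge contains both. The norm $\|\cdot\|$ is Euclidean.

\begin{definition}[Rigidity]
Let $\cH$ be a family of $r$-cliques of a graph $G$. The pair $(G,\cH)$ is {\em rigid} if
\begin{itemize}
\item[(R1)] every $(r-1)$-clique of $G$ is contained in a member of $\cH$, and
\item[(R2)] distinct members of $\cH$ share at most $r-3$ vertices.
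\end{itemize}
An $r$-uniform hypergraph is {\em rigid} if it forms a rigid pair with its $2$-skeleton.
\end{definition}

\begin{definition}[Chain]
A sequence of sets $H_1,\dots,H_\tau$ is a {\em chain from $f_0$ to $f_\tau$}, with {\em joints} $f_0,\dots,f_\tau$, if the $f_t$ are distinct pairs of vertices and $f_t\subseteq H_j$ holds exactly when $j\in\{t,t+1\}$.
\end{definition}

The following is a version of the Key Lemma of~\cite{BKPS}.

\begin{lemma}[Key Lemma]\label{lem:key}
Suppose that $(G,\cH)$ is rigid and that $\cH$ can be ordered as a chain $H_1,\dots,H_\tau$ with joints $f_0,\dots,f_\tau$. Then, for every $t\in[\tau]$, step $t$ of the $K_r$-process starting with $G_0=G-\{f_1,\dots,f_\tau\}$ adds the edge $f_t$ and no other.
\end{lemma}

\begin{proof}
A copy of $K_r^-$ in $G$ is the union of two $(r-1)$-cliques with $r-2$ common vertices. By (R1) and (R2), its vertex set is a member of $\cH$. Assume inductively that $G_{t-1}=G-\{f_t,\dots,f_\tau\}$. In this graph $H_j$ is complete if $j<t$, misses only $f_t$ if $j=t$, and misses the two edges $f_{j-1},f_j$ if $j>t$. So $f_t$ is the only edge added in step $t$.
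\end{proof}

\begin{lemma}[Growing a clique]\label{lem:grow}
Let $Q$ be a clique of $G_t$ with $|Q|\geq k$. Then $Q$ and the vertices with at least $k$ neighbours in $Q$ together form a clique of $G_{t+2}$.
\end{lemma}

\begin{proof}
Two vertices that are both joined to the same $k$-clique are adjacent one step later. Hence the vertices in question are joined to all of $Q$ in $G_{t+1}$, and to each other in $G_{t+2}$.
\end{proof}

The next lemma is the usual Gilbert--Varshamov argument.

\begin{lemma}\label{lem:hash}
For every $d\geq1$ there are $p\leq2\cdot8^d$ and a group homomorphism $h:\Z^d\to\Z_p$ such that $h(z)\neq0$ whenever $0<\|z\|^2\leq d$.
\end{lemma}

\begin{proof}
Such a vector satisfies $\sum_i|z_i|\leq d$, so there are at most $2^d\binom{2d}d\leq8^d$ of them. Take a prime $p$ with $8^d<p\leq2\cdot8^d$. Each of these vectors is non-zero modulo $p$, so a uniformly random linear form over $\Z_p$ vanishes on it with probability $1/p$. The union bound finishes the proof.
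\end{proof}

We also use two classical results. Hoeffding's inequality~\cite{Hoeffding} states that a sum of $d$ independent random variables with values in $[0,b]$ differs from its mean by more than $a$ with probability at most $2\exp(-2a^2/(db^2))$. The Andr\'asfai--Erd\H os--S\'os theorem~\cite{AES} states that a $K_{k+1}$-free graph on $N$ vertices with minimum degree greater than $\frac{3k-4}{3k-1}N$ is $k$-partite.

\section{Proof of Theorem~\ref{thm:lower} (the lower bound)}\label{sec:lower}

We first construct a rigid hypergraph whose $2$-skeleton contains an almost complete $k$-partite graph. We then blow it up so that each of its edges becomes a chain. Finally we link these chains and apply the Key Lemma.

\begin{lemma}[The base hypergraph]\label{lem:base}
There are an integer $q\geq2$ and a $\delta>0$ such that the following holds for all large $d$, with $m=q^{2d}$. There is a rigid $r$-partite $r$-uniform hypergraph $\cK$ with parts $U_1,\dots,U_k,A,B$ such that
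\begin{itemize}
\item[(a)] $|U_i|=m$ for all $i$, and $|A|,|B|\leq m^{3/5}$;
\item[(b)] distinct edges share at most one vertex of $U_1\cup\dots\cup U_k$;
\item[(c)] $\cK$ has at least $m^2-m^{2-\delta}$ edges.
\end{itemize}
\end{lemma}

Fix a prime $q>24^{10k}$, let $\Omega=\{0,\dots,q-1\}^d\subseteq\Z^d$, and take $h$ from Lemma~\ref{lem:hash}. For $u=(u_1,\dots,u_k)\in\Omega^k$ and $i\in[k-2]$ put
$$c_i(u)=u_i-2u_{i+1}+u_{i+2}\in\Z^d.$$
We call $u$ a \textit{progression} if every $c_i(u)$ is zero modulo $q$. Since $q>k$ is prime, any two entries of a progression can be prescribed arbitrarily, and they determine the others. In particular there are $q^{2d}=m$ progressions.

Let $\mu$ be the mean of $\|v-v'\|^2$ over all $v,v'\in\Omega$. As in~\cite{AMS}, we keep only the pairs whose distance is close to the average. A pair $v,v'\in\Omega$ is \textit{typical} if
$$\big|\,\|v-v'\|^2-\mu\,\big|\leq d/10,$$
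and a progression $u$ is \textit{typical} if $u_i,u_j$ is typical for all $i\neq j$. By Hoeffding's inequality, the proportion of progressions that are not typical is at most
\begin{equation}\label{eq:atypical}
k^2\exp\left(-d/(50q^4)\right).
\end{equation}

\begin{definition}[Labels]
The {\em coarse label} and the {\em fine label} of a progression $u$ are
\begin{align*}
\gamma(u)&=\Big(\big(c_i(u)\big)_{i\in[k-2]},\ \big(h(u_j)\big)_{j\in[k]},\ \big(\langle u_j,c_i(u)\rangle\big)_{i\in[k-2],\,j\in[k]}\Big),\\
\varphi(u)&=\Big(\gamma(u),\ u_2-u_1,\ \big(\langle u_1,u_j\rangle\big)_{j\in[k]}\Big).
\end{align*}
\end{definition}

Every coordinate of $c_i(u)$ lies in $\{-q,0,q\}$, and each inner product takes $O(d)$ values. So there are at most $3^{(k-2)d}(2\cdot8^d)^kd^{O(1)}=24^{kd}9^{-d}d^{O(1)}$ coarse labels, and at most $(2q)^dd^{O(1)}$ times as many fine labels. By the choice of $q$, for large $d$ there are
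\begin{equation}\label{eq:labels}
\text{at most $q^{d/10}$ coarse labels and at most $q^{11d/10}$ fine labels.}
\end{equation}

\begin{claim}[Fine labels]\label{cl:fine}
Let $u,u'$ be typical progressions with $\varphi(u)=\varphi(u')$. If $u_i=u_i'$ for some $i$, or if the pair $u_i,u'_j$ is typical for some $i\neq j$, then $u=u'$.
\end{claim}

\begin{proof}
The fine label determines all the differences $u_j-u_i$. Hence there is a $z\in\Z^d$ with $u'_\ell=u_\ell+z$ for all $\ell$. If $u_i=u_i'$, then $z=0$.

Suppose that $u_i,u'_j$ is typical, and let $D=u_j-u_i=u'_j-u'_i$. The fine label gives $\langle u_1,D\rangle=\langle u'_1,D\rangle$, that is, $\langle z,D\rangle=0$. Therefore
$$\|z\|^2=\|D+z\|^2-\|D\|^2=\|u'_j-u_i\|^2-\|u_j-u_i\|^2\leq d/5.$$
Since $h(z)=h(u'_1)-h(u_1)=0$, we get $z=0$.
\end{proof}

\begin{claim}[Coarse labels]\label{cl:coarse}
Let $v_1,\dots,v_k\in\Omega$ be pairwise typical. Suppose that, for each $j$, some typical progression with coarse label $\gamma_0$ has $v_j$ as its $j$th entry. Then $v=(v_1,\dots,v_k)$ is a typical progression and $\gamma(v)=\gamma_0$.
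\end{claim}

\begin{proof}
Fix a typical progression $u$ with $\gamma(u)=\gamma_0$. By assumption,
\begin{equation}\label{eq:same}
h(v_j)=h(u_j)\quad\text{and}\quad\langle v_j,c_i(u)\rangle=\langle u_j,c_i(u)\rangle\qquad\text{for all $i,j$.}
\end{equation}
Fix $i$ and write $c=c_i(u)$ and $c'=c_i(v)$. By linearity, $h(c')=h(c)$ and $\langle c',c\rangle=\|c\|^2$. The identity
$$\|x-2y+z\|^2=2\|x-y\|^2+2\|y-z\|^2-\|x-z\|^2$$
shows that both $\|c\|^2$ and $\|c'\|^2$ are within $d/2$ of $3\mu$. Hence $\|c'-c\|^2=\|c'\|^2-\|c\|^2\leq d$. As $h(c'-c)=0$, we have $c'=c$. This holds for every $i$, so $v$ is a progression, and \eqref{eq:same} gives $\gamma(v)=\gamma_0$.
\end{proof}

\begin{definition}[$\cK$]
Let $U_i=\{i\}\times\Omega\times\Omega$. Let $A$ be the set of pairs (fine label, coarse label) and $B$ the set of pairs (coarse label, fine label). For every ordered pair $u,u'$ of typical progressions, $\cK$ has the edge
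$$K(u,u')=\big\{(i,u_i,u_i')\mid i\in[k]\big\}\cup\big\{(\varphi(u),\gamma(u')),\ (\gamma(u),\varphi(u'))\big\}.$$
\end{definition}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Part (a) follows from \eqref{eq:labels}. Part (b) holds because two entries determine a progression. Part (c) follows from \eqref{eq:atypical} with $\delta=1/(200q^4\ln q)$.

For (R2), suppose that two edges share $k\geq3$ vertices. If two of these lie in $\bigcup_iU_i$, then the edges are equal by (b). Otherwise the edges share their vertices in $A$, in $B$ and in some $U_i$. They then have the same two fine labels, and are equal by Claim~\ref{cl:fine}.

For (R1), let $C$ be an $(r-1)$-clique of the $2$-skeleton. It misses exactly one part, and by symmetry we may assume that it contains a vertex $(\varphi_0,\gamma_0')\in A$. Let $I$ be the set of those $i$ for which $C$ meets $U_i$, and write $(i,v_i,v'_i)$ for the vertex of $C$ in $U_i$. The vectors $v_i$, $i\in I$, are pairwise typical, and so are the $v'_i$. Each $v_i$ is the $i$th entry of a typical progression with fine label $\varphi_0$. By Claim~\ref{cl:fine} all these progressions coincide; call this progression $u$.

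If $C$ misses $B$, then $I=[k]$. Each $v'_i$ is the $i$th entry of a typical progression with coarse label $\gamma'_0$. By Claim~\ref{cl:coarse}, $v'=(v'_1,\dots,v'_k)$ is a typical progression with this label, and so $C\subseteq K(u,v')$.

If $C$ contains a vertex $(\gamma_0,\varphi'_0)\in B$, then the argument that gave $u$ also gives a typical progression $u'$ with $\varphi(u')=\varphi'_0$ and $u'_i=v'_i$ for all $i\in I$. The vertices $(\varphi_0,\gamma'_0)$ and $(\gamma_0,\varphi'_0)$ are adjacent, so $\gamma_0$ is the first component of $\varphi_0$ and $\gamma'_0$ is the first component of $\varphi'_0$. Thus $\gamma(u)=\gamma_0$ and $\gamma(u')=\gamma'_0$, and $C\subseteq K(u,u')$.
\end{proof}

Each edge of $\cK$ will be replaced by a copy of the following chain. No rigidity is required of it.

\begin{lemma}[A chain through a Tur\'an graph]\label{lem:snake}
Let $L$ be large. The complete $k$-partite graph with parts $V_1,\dots,V_k$ of size $L$ contains a chain of $k$-cliques $Q_1,\dots,Q_T$ with joints $g_0,\dots,g_T$, such that $T=\binom k2L^2-O(L)$ and both $g_0$ and $g_T$ join $V_1$ to $V_2$.
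\end{lemma}

\begin{proof}
Reserve one vertex in each part. Number the other vertices $1,\dots,N$, where $N=k(L-1)$, so that $x\in V_i$ if and only if $x\equiv i\pmod k$. For $10\leq x\leq N$ choose $y_x\not\equiv x,x+1\pmod k$ with
$$y_x\in\{1,2,3\}\ \text{ if $x$ is even},\qquad y_x\in\{x-5,x-4,x-3\}\ \text{ if $x$ is odd}.$$
This is possible because $k\geq3$. For $11\leq x\leq N$, let \textit{row $x$} be the list of the edges $\{x,y\}$ in which $y$ runs monotonically from $y_{x-1}$ to $y_x$, skipping the values $y\equiv x\pmod k$. Concatenate the rows in increasing order of $x$. Row $x$ has $\rho x-O(1)$ edges, so the whole list consists of $\binom k2L^2-O(L)$ distinct edges. The endpoints of every listed edge differ by at least $3$.

Two consecutive edges of the list have the form $\{x,y\},\{x,y'\}$ with $|y-y'|\in\{1,2\}$, or the form $\{x,y_x\},\{x+1,y_x\}$. In both cases their three vertices lie in different parts, and the third side of this triangle is not listed. Adding the reserved vertices of the other $k-3$ parts gives a $k$-clique that contains these two listed edges and no others. These cliques form a chain whose joints are the listed edges.

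Finally, every row $x\geq k+10$ with $x\equiv1\pmod k$ contains an edge between $V_1$ and $V_2$. So we can make the chain start and end with such edges by discarding $O(L)$ cliques.
\end{proof}

\begin{definition}[$\cH_0$]
The hypergraph $\cH_0$ has vertex set $\bigcup_{i=1}^k(U_i\times V_i)\cup\big((A\cup B)\times[T]\big)$. For every $t\in[T]$ and every $K=\{w_1,\dots,w_k,\alpha,\beta\}\in\cK$, where $w_i\in U_i$, it has the edge
$$H(K,t)=\{(w_i,\ell)\mid i\in[k],\ \ell\in Q_t\cap V_i\}\cup\{(\alpha,t),(\beta,t)\}.$$
For $0\leq t\leq T$ we write $g_t(K)=\{(w_i,\ell)\mid i\in[k],\ \ell\in g_t\cap V_i\}$.
\end{definition}

\begin{claim}[The blow-up]\label{cl:blowup}
The hypergraph $\cH_0$ is rigid. For each $K\in\cK$, the sets $H(K,1),\dots,H(K,T)$ form a chain with joints $g_0(K),\dots,g_T(K)$, and none of these joints lies in a set $H(K',t)$ with $K'\neq K$.
\end{claim}

\begin{proof}
The statements about chains follow from Lemma~\ref{lem:snake} and Lemma~\ref{lem:base}(b).

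Let $C$ be an $(r-1)$-clique in the $2$-skeleton of $\cH_0$. Projecting to first coordinates maps $C$ injectively to a clique in the $2$-skeleton of $\cK$, and this clique lies in some $K\in\cK$. Since $|C|>k$, the clique $C$ has a vertex in $(A\cup B)\times\{t\}$ for some $t$. Every edge of $\cH_0$ through this vertex has the form $H(K',t)$. This determines the second coordinates of all vertices of $C$, and shows that $C\subseteq H(K,t)$. So (R1) holds.

If $H(K,t)$ and $H(K',t')$ share $k$ vertices, then so do $K$ and $K'$, and hence $K=K'$. Either one of the shared vertices lies in $(A\cup B)\times[T]$, or $Q_t=Q_{t'}$. In both cases $t=t'$, so (R2) holds.
\end{proof}

We now have about $m^2$ chains, which is too many to link with private vertices. Instead we let the links share vertices, using the constructions of Behrend~\cite{Behrend} and Ruzsa and Szemer\'edi~\cite{RS}.

\begin{lemma}[Wires]\label{lem:wires}
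Let $(G,\cH)$ be rigid. Let $X=\{x_i\}$, $Y=\{y_i\}$, $X'=\{x'_i\}$ and $Y'=\{y'_i\}$ be pairwise disjoint independent sets of $G$, each of size $m$ and indexed by $[m]$. Let $D\subseteq[m]^2$ be such that $x_iy_j$ and $x'_iy'_j$ are edges of $G$ for all $(i,j)\in D$. Then there are a set $Z$ of $O(m^{11/10})$ new vertices and, for each $(i,j)\in D$, a chain $W^1,W^2,W^3$ of $r$-sets from $x_iy_j$ to $x'_iy'_j$, called a {\em wire}, such that
\begin{itemize}
\item[(a)] $W^1\setminus Z=\{x_i,y_j\}$, $W^2\subseteq Z$ and $W^3\setminus Z=\{x'_i,y'_j\}$;
\item[(b)] no pair of vertices that meets $Z$ lies in sets of two different wires;
\item[(c)] adding the sets of all the wires to $\cH$, and as cliques to $G$, gives a rigid pair $(G^+,\cH^+)$. Moreover, $G^+[Z]$ is $(3r-8)$-colourable.
\end{itemize}
\end{lemma}

\begin{proof}
On the $3r-4$ symbols $x,y,x',y',2,3,\dots,3r-7$, fix three $r$-sets $S^1,S^2,S^3$ with
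$$|S^1\cap S^2|=|S^2\cap S^3|=2,\quad S^1\cap S^3=\emptyset,\quad x,y\in S^1\setminus S^2,\quad x',y'\in S^3\setminus S^2.$$
Identify $[m]$ with a subset of $[M]^{20}\subseteq\Z^{20}$, where $M=\lceil m^{1/20}\rceil$. The wire of $(i,j)$ is obtained from $S^1,S^2,S^3$ by replacing $x,y,x',y'$ with $x_i,y_j,x'_i,y'_j$, and each number $s$ with the new vertex
$$\big(s,\ \|j-i\|^2,\ i+s(j-i)\big).$$
The set $Z$ of new vertices has size $O(M^{22})=O(m^{11/10})$, and (a) holds. Note that $G^+-Z=G$.

Say that $(s,\cdot,z)\in Z$ has \textit{height} $s$ and \textit{position} $z$. Give $x_i,x'_i$ height $0$ and position $i$, and give $y_j,y'_j$ height $1$ and position $j$. In the wire of $(i,j)$, a vertex of height $s$ then has position $i+s(j-i)$. We call $j-i$ the \textit{direction} of this wire. An edge of $G^+$ that meets $Z$ joins vertices of different heights, so the positions of its ends determine $(i,j)$. This proves (b), and the heights properly colour $G^+[Z]$.

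Next we show that the three edges of any triangle with at least two vertices in $Z$ belong to the same wire. Each of these edges meets $Z$, so the three heights are distinct, say $s_1<s_2<s_3$. Let $b_{12},b_{23},b_{13}$ be the directions of the wires of the three edges. Comparing positions gives
$$(s_3-s_1)b_{13}=(s_2-s_1)b_{12}+(s_3-s_2)b_{23}.$$
A vertex of $Z$ records the norm of the direction of every wire through it, so the three directions have the same norm. By strict convexity they are equal. Two wires with the same direction and a common vertex coincide, so the three wires are the same.

To check (R1), it suffices to consider an $(r-1)$-clique $C$ of $G^+$ that contains some $z\in Z$. The neighbours of $z$ in $V(G)$ all lie in $X\cup Y$ or all lie in $X'\cup Y'$, so they span no triangle. Since $|C|\geq4$, the clique $C$ contains a second vertex $z'\in Z$. Let $\omega$ be the wire of the edge $zz'$. By the previous paragraph and (b), all edges of $C$ at $z$ or $z'$ belong to $\omega$, and hence so do all edges of $C$ that meet $Z$. If $C$ has two vertices outside $Z$, then they are neighbours of $z$ in $\omega$, so they form one of the two end joints of $\omega$. Thus $C$ is a clique in the $2$-skeleton of $\omega$. In that graph a vertex of $W^1\setminus W^2$ has all its neighbours in $W^1$, and likewise for $W^3$. So $C$ lies in one of $W^1,W^2,W^3$.

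Finally, by (a) and (b), a set of a wire shares at most $2\leq r-3$ vertices with any other member of $\cH^+$. This gives (R2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n$ be large, let $d$ be the largest integer with $m=q^{2d}\leq n^{5/6}$, and put
$$L=\left\lfloor\frac{n-n^{19/20}}{km}\right\rfloor.$$
Then $m=\Theta(n^{5/6})$ and $L=\Theta(n^{1/6})$. Form $\cK$ and $\cH_0$ with these parameters. Index each of $U_1$ and $U_2$ by $[m]$. Let $D$ be the set of those $(i,j)$ for which some edge of $\cK$ contains the $i$th vertex of $U_1$ and the $j$th vertex of $U_2$. This edge is unique by Lemma~\ref{lem:base}(b), and we denote it by $K_{ij}$.

To the $2$-skeleton of $\cH_0$ add two disjoint copies of $K_{m,m}$ on new vertices. Index all four sides by $[m]$, and write $\In(i,j)$ and $\Out(i,j)$ for the edges of the first and of the second copy. The new components have no triangles, so the resulting graph still forms a rigid pair with $\cH_0$. Now apply Lemma~\ref{lem:wires} five times, to add wires
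\begin{enumerate}
\item from $\In(i,j)$ to $g_0(K_{ij})$, for $(i,j)\in D$;
\item from $g_T(K_{ij})$ to $\Out(i,j)$, for $(i,j)\in D$;
\item from $\In(i,j)$ to $\Out(i,j)$, for $(i,j)\notin D$;
\item from $\Out(i,j)$ to $\In(i,j+1)$, for $i\in[m]$ and $j<m$;
\item from $\Out(i,m)$ to $\In(i+1,1)$, for $i<m$.
\end{enumerate}
In (1) and (2), two of the four independent sets are $U_1\times\{\ell_1\}$ and $U_2\times\{\ell_2\}$, where $\{\ell_1,\ell_2\}$ is $g_0$ or $g_T$, respectively. In (4) and (5) we shift the indices of the first $K_{m,m}$ cyclically. The lemma never adds an edge between existing vertices, so all the sets involved stay independent. Let $(G,\cH)$ be the rigid pair obtained in the end.

Order $\cH$ by going through the pairs $(i,j)$ lexicographically. If $(i,j)\in D$, take its wire of type (1), then $H(K_{ij},1),\dots,H(K_{ij},T)$, then its wire of type (2). If $(i,j)\notin D$, take its wire of type (3). Unless $(i,j)=(m,m)$, continue with the wire of type (4) or (5) that leads to the next pair.

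This ordering is a chain from $\In(1,1)$ to $\Out(m,m)$. Indeed, by Lemma~\ref{lem:wires}(a) and (b), the two inner joints of a wire lie in no set outside that wire. Every other joint has the form $\In(i,j)$, $\Out(i,j)$ or $g_t(K)$. By Lemma~\ref{lem:wires}(a), such a pair lies in a set of a wire only if it is an end joint of that wire. Together with Claim~\ref{cl:blowup}, this shows that each joint lies only in the sets next to it in the ordering.

The number of vertices of $G$ is
$$kmL+O\big(m^{3/5}L^2+m^{11/10}\big)\leq n-n^{19/20}+O(n^{11/12})\leq n-\tfrac12n^{19/20}.$$
Since $kmL=n-O(n^{19/20})$, the length $\tau$ of the chain satisfies
$$\tau\geq|\cK|\,T\geq(1-m^{-\delta})\big(1-O(1/L)\big)\binom k2m^2L^2\geq\rho\,\frac{n^2}2-n^{2-\eps}$$
for any fixed $\eps<\min\{5\delta/6,1/20\}$. After adding isolated vertices, Lemma~\ref{lem:key} gives $M_r(n)\geq\tau$.

It remains to make the starting graph percolate. By construction, $G$ has a proper colouring with a number $\chi$ of colours that depends only on $r$. Add isolated vertices, coloured arbitrarily, until $G$ has exactly $n-(k-2)-k\chi$ vertices. Let $G_0$ be the starting graph from Lemma~\ref{lem:key}, and let $f_\tau$ be the last joint. Let $C$ consist of $f_\tau$ and $k-2$ new vertices, and add to $G_0$ all edges inside $C$ except $f_\tau$. For each colour class $I$, add $k$ further new vertices and join them to all of $C\cup I$. Call the set of these $k\chi$ vertices $S$.

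During the first $\tau-1$ steps of the original process $f_\tau$ is absent. A clique inside $C\cup I$ then has at most $k-1$ vertices. Indeed, either it lies in $C$, or it contains a vertex of $I\setminus C$, whose only possible neighbours in $C\cup I$ are the two non-adjacent ends of $f_\tau$. It follows that no new vertex lies in a $(k+1)$-clique, and hence none lies in a copy of $K_r^-$. So the first $\tau$ steps of the process are unchanged. After step $\tau$ the set $C$ is a $k$-clique, and by Lemma~\ref{lem:grow} the set $C\cup S$ then becomes a clique. Every other vertex has $k$ neighbours in $S$, so by the same lemma the process ends with $K_n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper} (the upper bound)}\label{sec:upper}

As in~\cite{FMS3,LNPS}, we consider a graph formed by choosing one new edge from each step. We show that a very slow process must fill in an almost complete $k$-partite graph, and that too few vertices and non-edges remain to keep it slow. Put $\eta=1/(10k^2)$, and note that $\rho-2\eta>\frac{3k-4}{3k-1}$.

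\begin{lemma}[Dense graphs fill up quickly]\label{lem:dense}
Let $N$ be large, and let $F$ be an $N$-vertex graph with minimum degree at least $(\rho-2\eta)N$ that contains $K_{k+1}$. Then the $K_r$-process starting with $F$ reaches $K_N$ within six steps.
\end{lemma}

\begin{proof}
Every vertex has at most $(1/k+2\eta)N<0.36N$ non-neighbours. So if $Q$ is a clique with $|Q|\geq k+1$, then the number of vertices with fewer than $k$ neighbours in $Q$ is at most
$$\frac{|Q|}{|Q|-k+1}\left(\frac1k+2\eta\right)N.$$
For $|Q|=k+1$ this is less than $3N/4$, so by Lemma~\ref{lem:grow} there is a clique of size at least $N/4$ after two steps. For such a clique the bound is less than $0.4N$, so there is a clique of size at least $0.6N$ after four steps. Every vertex has at least $k$ neighbours in this clique, and two more steps complete the graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
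Let $\eps=(2k)^{-k-2}$ and $\Delta=n^{1+\eps}$. Suppose that $n$ is large and that some $K_r$-process $(G_t)$ on $n$ vertices has running time $\tau\geq\rho n^2/2-\Delta$. For each $t\in[\tau]$ choose an edge $e_t$ added in step $t$, and an $r$-clique $H_t$ of $G_t$ containing $e_t$. Let $\Gamma$ be the graph with edges $e_1,\dots,e_\tau$.

Delete vertices from $\Gamma$ one at a time, as long as the current number $j$ of vertices exceeds $\eta n$ and some vertex has degree less than $(\rho-\eta)j$. If this reached $j\leq\eta n$, we would have $\tau\leq\eta^2n^2/2+(\rho-\eta)n(n+1)/2$, which is false. So we stop at a set $W$ of size $N>\eta n$ such that $\Gamma[W]$ has minimum degree at least $(\rho-\eta)N$. Moreover,
\begin{equation}\label{eq:edges}
e(\Gamma[W])\geq\tau-(\rho-\eta)\sum_{j=N+1}^nj\geq\rho\,\frac{N^2}2-\Delta+\frac\eta3\,n(n-N).
\end{equation}

Choose $t^*$ so that exactly eight edges $e_t$ of $\Gamma[W]$ have $t>t^*$. The last of these is not in $G_{t^*+7}$. The graph $G_{t^*+1}[W]$ has minimum degree at least $(\rho-\eta)N-8\geq(\rho-2\eta)N$, so it is $K_{k+1}$-free by Lemma~\ref{lem:dense}. By the Andr\'asfai--Erd\H os--S\'os theorem, $W$ has a partition into sets $P_1,\dots,P_k$ that are independent in $G_{t^*+1}$.

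From now on, adjacency refers to $G_{t^*}$. There are at most $\rho N^2/2$ pairs between different parts, and at least $e(\Gamma[W])-8$ of them are edges. So by \eqref{eq:edges}, both $n(n-N)$ and the number of non-adjacent pairs between different parts are $O(\Delta)$. Give each vertex $v\notin W$ the \textit{weight} $n$. Give each $v\in P_i$ the weight $1$ plus the number of its non-neighbours in $W\setminus P_i$. The total weight is then $O(\Delta)$. For $0\leq\ell\leq k+1$ put
$$\theta_\ell=n^{1-\eps(2k)^\ell}.$$
The number of vertices of weight at least $\theta_\ell$ is
\begin{equation}\label{eq:heavy}
O(\Delta/\theta_\ell)=O\big(n^{2\eps(2k)^\ell}\big).
\end{equation}

Call $t\leq t^*$ \textit{light} if both ends of $e_t$ have weight less than $\theta_{k+1}$. By \eqref{eq:heavy} only $O(n^{1/k})$ vertices have weight at least $\theta_{k+1}$. Since $\Gamma[W]$ has $\Omega(n^2)$ edges, there are $\Omega(n^2)$ light times. We obtain a contradiction by showing that there are only $o(n^2)$.

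Let $t$ be light. The set $H_t\setminus e_t$ has $k$ vertices. So for some $\ell\in\{0,\dots,k\}$, no vertex of $H_t$ has its weight in $[\theta_{\ell+1},\theta_\ell)$. Let $S$ be the set of vertices of $H_t$ of weight at least $\theta_\ell$, and let $R=H_t\setminus S$. Then $|S|\leq k$ and $e_t\subseteq R\subseteq W$. The vertices of $R$ lie in distinct parts and have weight less than $\theta_{\ell+1}$. Write $\Lambda(S)$ for the set of vertices adjacent to every vertex of $S$; it contains $e_t$.

Let $u$ be an end of $e_t$, say $u\in P_i$, and let $u'\neq u$ be another vertex of $\Lambda(S)\cap P_i$. Then $u'\notin H_t$. If $u'$ were adjacent to all of $R\setminus\{u\}$, then $u$ and $u'$ would both be joined to the clique $H_t\setminus\{u\}$. The pair $uu'$ would then be an edge of $G_{t^*+1}$, which is impossible. So $u'$ is a non-neighbour of one of the at most $k-1$ vertices of $R\setminus\{u\}$, and therefore
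$$|\Lambda(S)\cap P_i|\leq k\theta_{\ell+1}.$$
Hence $e_t$ lies in the union of those sets $\Lambda(S)\cap P_i$ that have size at most $k\theta_{\ell+1}$. This union depends only on $\ell$ and $S$, and has $O(\theta_{\ell+1})$ vertices. So each pair $(\ell,S)$ arises from $O(\theta_{\ell+1}^2)$ light times.

By \eqref{eq:heavy}, for a given $\ell$ the number of choices for $S$ is $O\big(n^{\eps(2k)^{\ell+1}}\big)=O(n/\theta_{\ell+1})$. The number of light times is thus at most $\sum_{\ell=0}^kO(n\theta_{\ell+1})=o(n^2)$, which is the desired contradiction.
\end{proof}

\end{document}
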